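\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\La}{\Lambda}

\title{Two-dimensional Lorentz process for magnetotransport:\\ quenched diffusion up to stretched exponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A charged particle moves in the plane, in a transverse magnetic field, among Poisson distributed hard disks of radius $\e$ and density of order $\e^{-1}$. We prove that, on the diffusive scale, the generalized Boltzmann process describes its path up to times $\exp(\e^{-a_0})$, for some $a_0>0$. This holds for every nonzero field, and for all obstacle configurations outside a set of stretched exponentially small probability. In particular we obtain a quenched invariance principle on all polynomial time scales. The invariance principle was previously known on average over the obstacles, for times $o\big((\e|\log\e|)^{-1}\big)$.
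\end{abstract}

\noindent{\it Keywords:} Lorentz gas; magnetic field; low-density limit; quenched invariance principle; recollisions; renormalization.

\section{Introduction}

Let $\omega$ be a Poisson process in $\R^2$ of intensity $\mu/\e$, with law $\PP$, and place a hard disk (obstacle) of radius $\e$ at each of its points. Overlaps are allowed. A point particle of unit speed is reflected elastically by the obstacles, and between collisions it runs counterclockwise along circles of radius $1$. The parameter $\mu>0$ is fixed and arbitrary. By a change of units this covers every nonzero value of the magnetic field. We write $\xi^\e(t)$ for the position at time $t$. A particle starting inside an obstacle stays at rest.

A given Larmor circle meets no obstacle with probability
\[
\kappa=e^{-4\pi\mu}.
\]
Thus circling orbits, and repeated collisions with one obstacle, survive as $\e\to0$. Bobylev et al.\ \cite{BMHH,BMHH1} found the resulting kinetic equation with memory. Nota, Saffirio and Simonella \cite{NSS}, extending the method of Gallavotti \cite{Ga}, proved that the Lorentz process converges to the associated \emph{generalized Boltzmann process} $\xi$. Their theorem concerns a fixed time interval and is annealed, that is, averaged over $\omega$. Lutsko and T\'oth \cite{LT2} then proved an annealed invariance principle for times $T\to\infty$ with $T\e|\log\e|\to0$. Nota, Nowak and Saffirio \cite{NNS} derived the heat equation in a related annealed regime, for weak enough fields.

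A rough count explains the threshold in \cite{LT2}. In time $T$ the particle meets about $T$ obstacles and spends a time of order $\log T$ near each. It therefore undergoes about $\e T\log T$ recollisions with old obstacles. When this number is large, the orbit can no longer be identified with a Markovian path. If each recollision is charged as an error of order one, the total error exceeds $\sqrt T$ before $T=\e^{-2}$. Yet the \emph{proportion} of recollisions stays small as long as $\log T\ll\e^{-1}$, so the kinetic prediction should last much longer. We prove that it does.

Set $\xi^\e_T(t)=T^{-1/2}(\xi^\e(Tt)-\xi^\e(0))$ for $t\in[0,1]$, and define $\xi_T$ in the same way. Let $W$ be a standard planar Brownian motion, and let
\begin{equation}\label{eq:D}
D=\frac{\gamma}{2(1+\gamma^2)},\qquad \gamma=2\mu\Big(1+(1-\kappa)\sum_{k\ge1}\frac{\kappa^{k-1}}{4k^2-1}\Big)
\end{equation}
be the kinetic diffusion coefficient of the non-circling particles (cf.\ \cite{BMHH,BMHH1}).

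\begin{theorem}\label{thm:main}
There is an absolute constant $a_0>0$ with the following property. Let $\mu,\eta>0$, let $f_0$ be a probability density on $\R^2\times S^1$, and let $\Phi$ be a bounded Lipschitz function on $C([0,1],\R^2)$. For $\e$ small enough and all
\[
1\le T\le\exp(\e^{-a_0}),
\]
we have
\begin{equation}\label{eq:main}
\PP\Big(\Big|\int\Phi(\xi^\e_T)\,f_0(z)\,dz-E\,\Phi(\xi_T)\Big|>\eta\Big)\le\exp(-\e^{-a_0}).
\end{equation}
Here the integral is over the initial state $z$, with $\omega$ fixed, and $\xi$ has initial law $f_0$. Moreover, as $T\to\infty$,
\begin{equation}\label{eq:BM}
E\,\Phi(\xi_T)\longrightarrow\kappa\,\Phi(0)+(1-\kappa)\,E\,\Phi(\sqrt{2D}\,W).
\end{equation}
\end{theorem}

We add three comments.\\
(i) The estimate is quenched. Take $\e=1/k$ and $T\to\infty$ in the stated range. By the Borel--Cantelli lemma the invariance principle holds almost surely, however the configurations for different $k$ are coupled. Averaging over $\omega$ and using Euclidean invariance gives the annealed statement for any fixed initial state.\\
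(ii) The exponent $a_0$ is small, and we have not tried to optimize it. The limit $T\to\infty$ at fixed $\e$ remains open. For $\log T\gg\e^{-1}$ most collisions should be recollisions, and our method gives no information.\\
(iii) The field is used in an essential way in Lemma \ref{lem:return}, through the fact that an arc cannot be retraced backwards. We make no claim for zero field.

\smallskip
The proof does not couple the whole orbit with a Markov process. We select certain collisions near the nodes of a lattice, called \emph{cuts}, at which the Boltzmann process regenerates exactly. For the Lorentz process in a typical fixed configuration, past and future at a cut turn out to be almost independent, whatever happens far away. The fluxes of orbits between nodes then behave like an electrical network, from which nodes can be eliminated one at a time. By Liouville's theorem each elimination error is a local circulation. For this reason the errors add up over the scales, and are not amplified. A separate geometric argument excludes rare orbits which travel very far without a cut.

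The short-time coupling that we use is that of \cite{LT1,LT2}. The cuts are an instance of Nummelin splitting \cite{Nu}; a regeneration structure is also used in \cite{LT2}. Elimination with approximate Schur complements appears in algorithms for Eulerian networks \cite{Co}.

Without a field, quenched convergence at fixed times goes back to \cite{BBS}, and T\'oth \cite{To} has a semi-quenched invariance principle beyond the kinetic scale in three dimensions. The result closest in spirit to ours is that of Elboim, Gloria and Hern\'andez \cite{EGH}. They prove annealed diffusion up to superpolynomial times for the lattice mirror model in dimension $d\ge4$. Their multiscale argument rests on the rarity of self-intersections, which is not available in the plane.

Section \ref{sec:L} collects the tools for the mechanical system, and Section \ref{sec:B} treats the Boltzmann process and the cuts. Section \ref{sec:M} proves the loss of memory at a cut, and Section \ref{sec:T} bounds long excursions. Theorem \ref{thm:main} is proved in Section \ref{sec:P}.

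\section{The Lorentz process}\label{sec:L}

We use the parameters
\[
\La=\lceil\e^{-a}\rceil,\quad L=e^{\La^{1/3}},\quad m=\La^{40},\quad w=\La^{3000},\quad N=w^3,\quad \delta=\La^{-1000},\quad \rho=\e^{1/4}.
\]
The absolute constant $a>0$ is so small that each of the finitely many powers of $w$ met below is less than $\e^{-1/200}$. We shall take $a_0=a/4$. Constants $C$ may depend on $\mu$, and $\e$ is always small. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-\La/C}$. This property is stable under intersections of $L^C$ events. We identify $\R^2$ with $\mathbb C$, and an obstacle with its center.

\begin{definition}[Arcs and flux]
The guiding center of $z=(x,v)$ is $q=x+iv$. An arc is a maximal collisionless piece of an orbit, and it is circling if it is a free full circle. An encounter is a maximal sequence of consecutive collisions with one obstacle. The flux of a set $\mathcal A$ of arcs is
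\[
\nu(\mathcal A)=\int\#\{\text{arcs of $\mathcal A$ with center }q\}\,dq .
\]
\end{definition}

Liouville measure $dz$ is the product of $\nu$ and arc length. The arcs with center in the ball $B(x,r)$ have flux at most $\pi r^2+4\pi\e\,\#(\omega\cap B(x,r+2))$.

A collision with the obstacle $c$ rotates $q$ about $c$, in a fixed sense, by the angle $2\beta$, where
\[
\cos\beta=\frac{r^2+\e^2-1}{2r\e},\qquad r=|q-c|,\qquad \beta\in(0,\pi)
\]
(see \cite{NSS}). This map preserves area. Hence the passage from an arc to the next preserves $\nu$, and the dynamics is defined almost everywhere. In particular, for any sets of arcs $\Sigma$ and $\mathcal A$,
\begin{equation}\label{eq:flux}
\int_\Sigma\#\{\text{visits to $\mathcal A$ before the $k$-th return to }\Sigma\}\,d\nu\le k\,\nu(\mathcal A).
\end{equation}
Indeed, an arc of $\mathcal A$ is counted only from its last $k$ visits to $\Sigma$. Here and below, a return that never happens is placed at infinite time.

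We attach to the successive collisions of an orbit independent marks, uniform in $[0,1]$. They do not affect the motion. Measures of sets of orbits are always averaged over the marks, and \eqref{eq:flux} also holds for sets defined in terms of marks.

The \emph{explored region} is the closed $\e$-neighborhood of the past path. Given the orbit up to a stopping time, $\omega$ is still Poisson outside this region. The center touched at time $t$ with normalized impact parameter $b\in[-1,1]$ has area element $dc=\e\,dt\,db$. We shall also use the Mecke formula \cite{LP},
\[
\EE\sum_{c\in\omega}F(c,\omega)=\frac\mu\e\int\EE F(c,\omega\cup\{c\})\,dc,
\]
and an elementary fact. If two unit circles have centers at distance at least $s$, then the part of one lying within distance $u$ of the other has length at most
\begin{equation}\label{eq:circles}
C(u/s+\sqrt u).
\end{equation}

\begin{lemma}[Spreading]\label{lem:spread}
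Fix $q$. For $c$ in the annulus $\big||c-q|-1\big|<\e$, let $q_j(c)$ be the guiding center after $j\ge1$ consecutive collisions with $c$. Let $C\e\le s\le1$. Apart from a set of area $C\e s$, the annulus splits into $2j$ pieces on each of which $q_j$ is injective and $\e^{-1}dc\le C(js)^{-1}dq_j$. Consequently, for all $Y\subset\R^2$,
\begin{equation}\label{eq:spread}
\e^{-1}|\{c:q_j(c)\in Y\}|\le C(|Y|^{1/2}+\e).
\end{equation}
\end{lemma}

\begin{proof}
Take $q=0$ and $c=re^{i\psi}$. Then $r=\e\cos\beta+(1-\e^2\sin^2\beta)^{1/2}$, so $\e^{-1}dc\le C\,d\psi\,d\beta$. We have $|q_j|=2r|\sin j\beta|$, and $\arg q_j-\psi$ depends only on $\beta$. The Jacobian of $(\psi,\beta)\mapsto q_j$ is thus $|2r^2j\sin2j\beta+O(\e)|$. Discard the set $\{|\sin2j\beta|<s\}$. On each remaining interval $|q_j|$ is monotone in $\beta$, which gives the first claim. The left side of \eqref{eq:spread} is then at most $C(s+|Y|/s)$, and we optimize in $s$.
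\end{proof}

Given a point $x$, an arc is \emph{local} if its center is in $B(x,3w)$. We write $\PP_x$ and $\EE_x$ for probability and expectation conditional on $\omega$ outside $B(x,2w)$. A \emph{local observable} $G(z,\omega)$ is a fixed function, bounded by $1$, of the orbit of $z$ followed in both time directions up to the $N$-th local arc. It vanishes if $z$ is covered by an obstacle.

\begin{lemma}[Concentration]\label{lem:conc}
Let $\mathfrak m$ be a probability measure on $B(x,w)\times S^1$ under which the guiding center has density at most $\e^{-7/10}$. Let $G$ be a local observable and $F=\int G\,d\mathfrak m$. Then, for every configuration outside $B(x,2w)$,
\[
\PP_x(|F-\EE_xF|>\e^{1/10})\le e^{-\La}.
\]
\end{lemma}

\begin{proof}
Let $\nabla_cF$ be the change in $F$ when an obstacle $c\in B(x,2w)$ is added. The arcs crossing its boundary are local and have flux at most $C\e$. By \eqref{eq:flux}, the guiding centers of the affected points $z$ fill an area at most $CN\e$. So $|\nabla_cF|\le b_1:=CN\e^{3/10}$. For fixed $z$, the relevant $c$ fill an area at most $CN\e$. So $\frac\mu\e\int|\nabla_cF|^2dc\le b_2:=CNb_1$. Under these two bounds, Wu's inequality for Poisson functionals \cite{Wu} states that
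\[
\PP_x(F-\EE_xF>u)\le\exp\Big(-\frac{u}{2b_1}\log\Big(1+\frac{b_1u}{b_2}\Big)\Big).
\]
Applied to $\pm F$ with $u=\e^{1/10}$, it gives the bound $2\exp(-\e^{-1/10}/(CN^2))$.
\end{proof}

\section{The generalized Boltzmann process}\label{sec:B}

The process $\xi$ of \cite{NSS} is driven by a Poisson process of pairs $(t,b)\in\R_+\times[-1,1]$, of intensity $\mu\,dt\,db$. At each such time a \emph{fresh} collision turns the velocity by the angle $2\arccos b$. The same deflection is repeated after every full turn, until the next fresh collision. If there is no collision in $[0,2\pi]$, the particle circles forever.

\begin{lemma}\label{lem:IP}
Conditioned on not circling, $\xi_T$ converges in law to $\sqrt{2D}\,W$ as $T\to\infty$. In particular \eqref{eq:BM} holds. The probability of travelling a distance $u$ within $k$ collisions is at most $Ce^{-u^2/(Ck)}$.
\end{lemma}

\begin{proof}
Let $v_k$ be the velocity before the $k$-th fresh collision, and $\chi_k$ the total deflection in that encounter. Let $\zeta_k$ be the time to the next fresh collision, modulo $2\pi$. All the $\chi_k$ and $\zeta_k$ are independent. Since $E\,e^{2ij\arccos b}=(1-4j^2)^{-1}$,
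\[
A:=Ee^{i\chi_k}=1-\frac{\gamma}{2\mu},\qquad A':=Ee^{i\zeta_k}=\frac{2\mu}{2\mu-i}.
\]
We have $v_{k+1}=v_ke^{i(\chi_k+\zeta_k)}$, and the guiding center jumps by $iv_k(e^{i\chi_k}-1)$. Adding $i(A-1)(1-AA')^{-1}(v_{k+1}-v_k)$ turns this jump into a bounded martingale increment. Azuma's inequality and the martingale invariance principle now apply. The limit is isotropic because $v_k$ equidistributes. Summing the correlations of the jumps gives the variance per step
\[
2(1-A)-2(1-A)^2\,\mathrm{Re}\,\frac{A'}{1-AA'}=\frac{2(1-A)}{1+\gamma^2}.
\]
There are $2\mu$ steps per unit time, so the total variance per unit time is $4D$.
\end{proof}

We now define the regeneration events. The points of $\LL_0=10\Z^2$ are called \emph{nodes}. Let
\[
U=B(i,\tfrac1{100})\cup B(-i,\tfrac1{100}),\qquad U'=B(1,\tfrac1{100})\cup B(-1,\tfrac1{100}).
\]
For $q\in U$ and $q'\in U'$, the unit circles around $q$ and $q'$ cross exactly once in $B(0,\frac15)$, near the origin and almost orthogonally. Let $z(q)$ be the phase point at which the first circle enters this ball, and $z'(q')$ the one at which the second leaves it. Let $\Gamma(q,q')$ be the path from $z(q)$ to $z'(q')$ with one collision, at the crossing. The rate of such collisions is $\mu\,dt\,db=k(q,q')\,dq'$, where $k(q,q')=\frac\mu2(4-|q-q'|^2)^{-1/2}$. Put
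\[
\theta(q,q')=\theta_0\,e^{2\mu\,\mathrm{length}(\Gamma)}/k(q,q'),
\]
with a constant $\theta_0>0$ such that $\theta\le1$.

\begin{definition}[Cut]
A collision of a Lorentz or Boltzmann orbit is a cut at the node $x$ if:
\begin{itemize}
\item the orbit follows a path $x+\Gamma(q,q')$ through this collision;
\item there is a collision less than one time unit before this path, and one less than one time unit after it;
\item the mark of the collision is at most $\theta(q,q')$.
\end{itemize}
The cut is dated at the start of the path, and it is completed at the next collision.
\end{definition}

Time reversal, composed with the reflection in the diagonal, preserves the model and the cuts. Each statement about forward orbits therefore has a backward counterpart.

Suppose that the Boltzmann process reaches $z(q)$ less than one time unit after a collision. It then follows $\Gamma(q,q')$, with a mark at most $\theta$, with probability $\theta_0\,dq'$, whatever its past. A collision within the next time unit is fresh, and erases the last deflection from memory. So the portions of the path between the paths $\Gamma$ of successive cuts are i.i.d.\ up to translation. The nodes of the successive cuts form a random walk $S$ on $\LL_0$. Its step law $p$ is everywhere positive, and it is symmetric because $U=-U$ and $U'=-U'$.

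From any non-circling state, a cut occurs within a bounded time with probability bounded below. Hence $p$ has exponential tails. So do the times between cuts, which form a stationary $1$-dependent sequence. We call their mean $\bar\tau$. By Lemma \ref{lem:IP},
\begin{equation}\label{eq:walk}
T^{-1/2}\big(S_{\lfloor tT/\bar\tau\rfloor}-S_0\big)\Rightarrow\sqrt{2D}\,W(t).
\end{equation}
We use two standard consequences of the local limit theorem in the plane \cite{LL}.
\begin{itemize}
\item[(W1)] The Green function of $S$ killed outside a square of side $L$ is at most $C\log L$.
\item[(W2)] Let $\ell\in10\mathbb N$, $\ell\le L$. From any node, $S$ hits $\ell\Z^2$ within $\ell^2$ steps with probability at least $1/(C\log L)$. Hence the hitting time has second moment at most $C\ell^4\log^2L$. Also, except with probability $e^{-\La}$, the hit occurs before $S$ has moved a distance $\La^2\ell$.
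\end{itemize}

A piece of Lorentz orbit is \emph{simple} if no obstacle has two encounters in it, distinct obstacles hit are at distance at least $\rho$, and distinct arcs have centers at distance at least $\rho$.

\begin{lemma}[Short-time coupling]\label{lem:couple}
Start the Lorentz process either (a) at a fixed phase point, or (b) where a fixed circle leaves an additional obstacle, chosen uniformly among those meeting the circle. It can be coupled with the Boltzmann process, which in case (b) starts with a fresh collision, so that the following holds up to time $w^4$ with probability at least $1-\e^{1/9}$.

The two processes have the same sequence of collisions, whose times, positions and guiding centers differ by at most $\e^{3/4}$. They have the same cuts from the third collision on. The Lorentz orbit is simple. In case (a), no circle after the first passes within $\rho$ of the initial point.
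\end{lemma}

By the Mecke formula, case (b) describes non-circling arcs sampled from $\EE\nu$.

\begin{proof}
Construct the Lorentz process from the same pairs $(t,b)$. Each pair proposes an obstacle, which is discarded if its center lies in the region explored earlier. The initial point is covered only with probability $O(\e)$.

Consider the Boltzmann path. We may assume that it has at most $w^5$ collisions. Estimate \eqref{eq:spread} holds for its fresh collisions, with the same proof. Two centers of one encounter are at distance $2|\sin j\beta|$ for some $j\ge1$. Hence, except with probability $w^C\rho^{1/2}$, the following hold.
\begin{itemize}
\item Distinct arcs have centers at least $2\rho$ apart.
\item No circle passes within $2\rho$ of the initial point or of an earlier collision point, other than the starting point of its own arc.
\item No waiting time for a fresh collision is within $3\rho$ of $2\pi\Z$.
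\end{itemize}
By \eqref{eq:circles}, except with a further probability $w^C\rho$, no fresh collision is within $\rho^2$ of an earlier circle other than the incoming one.

On this event, induct on the collisions. The impact parameters are prescribed, so each Lorentz step is a rigid motion within $O(\e)$ of the Boltzmann step. The accumulated error is at most $\e w^C\ll\rho^2$. Thus no proposal is discarded (unless both processes circle), and no old obstacle is met. Finally, the cuts can differ only if a center, a time or a mark lies within $C\e^{3/4}$ of a threshold in their definition. This has probability at most $w^C\e^{3/8}$.
\end{proof}

\section{Loss of memory at a cut}\label{sec:M}

Fix a point $x$. A \emph{passage} is a maximal run of consecutive arcs with centers in $B(x,w)$. It is \emph{deep} if one of these centers is in $B(x,w/2)$. A forward orbit reaches its \emph{horizon} once it has had $N$ local arcs or $w/(10\La)$ deep passages. Fractions of the horizon are defined by scaling both numbers. An arc \emph{aims at} a point if its full circle passes within $\rho$ of that point.

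The next lemma says that no exterior configuration can steer the particle back to a prescribed point in few passages. It puts no restriction on the time spent far from $x$.

\begin{lemma}[No return]\label{lem:return}
Let $y(\cdot)$ be a deterministic measurable function with values in $B(x,20)$. Consider the non-circling arcs, with center $q\in B(x,10)$, for which some later arc before the horizon aims at $y(q)$. Their flux has $\EE_x$-expectation at most $\e^{1/10}$.
\end{lemma}

\begin{proof}
Let $c_0$ be the obstacle at which the initial arc starts. Order the obstacles by their first encounter, with $c_0$ the oldest. The \emph{landmarks} of an obstacle $c\ne c_0$ are $y(q)$ and the older obstacles in $B(x,w/2)$.

\emph{Step 1: exceptional sets.} We show that, outside a set of expected flux $\e^{1/10}$, the following hold up to the horizon.
\begin{itemize}
\item[(a)] Let $c\ne c_0$ lie in $B(x,w/2)$. Between the first collision with $c$ and the start of its second encounter, no arc aims at a landmark of $c$. Also, no later arc leaving $c_0$ in its first encounter aims at $y(q)$.
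\item[(b)] Suppose that $c\in B(x,w/2)$, when first hit, is within $\rho^2$ of the circle of an earlier arc. Then the center of that arc is within $\rho/2$ of the center of the incoming arc.
\item[(c)] A run of arcs within a passage that hits no new obstacle explores a new area less than $\La\e$.
\item[(d)] Every passage is simple. The first one is counted from the initial arc.
\end{itemize}
For (a)--(c), use the Mecke formula to fix $(q,c_0)$. These pairs have bounded total mass.

For (a), apply the formula again, to $c$. Until $c$ is hit, the orbit is the one in the configuration without $c$. Fix the local arc of that orbit on which $c$ is hit; this determines the landmarks. In the configuration without $c$, let $Y$ be the set of centers of local arcs from which an arc aiming at a landmark is reached within $N$ local arcs. Add to $Y$ the centers of all circles aiming at a landmark. The set $Y$ does not depend on $c$. With overwhelming probability no circle centered in $B(x,w)$ meets more than $\La$ obstacles, and then \eqref{eq:flux} gives $|Y|\le CN^2\La\rho$. After its first encounter with $c$, the orbit follows the dynamics without $c$ until the second. So a violation forces $q_j(c)\in Y$ for some $j\le N$. By \eqref{eq:spread} this has total probability at most $w^C\rho^{1/2}$. The claim about $c_0$ is \eqref{eq:spread} with $c_0$ as the variable.

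Property (b) fails with probability at most $CN^2\rho$, by \eqref{eq:circles}. For (c), given the past, the continuation among the known obstacles is determined. The first $\La\e$ of new area along it is empty with probability $e^{-\mu\La}$, and there are at most $N$ starting arcs.

For (d), consider the non-circling arcs centered in $B(x,w)$ for which the rest of the passage is not simple. The non-circling Boltzmann process leaves $B(x,w+3)$ before time $w^4$ w.o.p. So by Lemma \ref{lem:couple} these arcs have expected flux at most $Cw^2\e^{1/9}$. Now apply \eqref{eq:flux}, which costs a factor $N$.

\emph{Step 2: second encounters advance slowly.} Assume (a)--(d). Suppose that, before a passage $P$ other than the first, no obstacle in $B(x,r)$ has had two encounters, where $w/4\le r\le w/2-2$. We claim that no obstacle $c_*\in B(x,r-2\La)$ has its second encounter in $P$.

Suppose otherwise. Take the maximal stretch of $P$ which ends at $c_*$ and hits only obstacles of $B(x,r-5)$. Its endpoints are at least $2\La-8$ apart. By (d), $c_*$ was hit before $P$. The stretch hits no new obstacle $c$. Indeed $c_*$ would be a landmark of $c$, and $c$ has no second encounter in $P$, contradicting (a).

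Let $\alpha$ be an arc of the stretch, going from $c'$ to $c''\ne c'$. Let $\alpha'$ be an arc before $P$, going from $e'$ to $e''$, whose center is within $\rho^2/2$ of that of $\alpha$. Then $e',e''\in B(x,r)$, so each has had only one encounter before $P$. We show that
\begin{equation}\label{eq:reverse}
e'=c'',\qquad e''=c'.
\end{equation}
Suppose first that some $c\in\{c',c''\}$ is neither $e'$ nor $e''$. The circle of $\alpha'$ passes within $\rho^2$ of $c$. By (a), $c$ is not older than $e'$. So $c$ was first hit by an arc $\alpha''$ later than $\alpha'$, leaving an obstacle $e\in B(x,r)$ in its first encounter. By (b), the centers of $\alpha'$ and $\alpha''$ are within $\rho/2$. Hence $\alpha''$ aims at $e'$, and (a) forces $e=e'$. But then $\alpha'$ and $\alpha''$ lie in one passage, contradicting (d).

Thus $\{c',c''\}=\{e',e''\}$. If $c'=e'$, then $c'$ is a landmark of $c''$. The arc of $P$ arriving at $c'$ aims at it before the second encounter with $c''$, contradicting (a). This proves \eqref{eq:reverse}.

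Both arcs run counterclockwise. So \eqref{eq:reverse} says that they are complementary arcs of almost the same circle, and their $\e$-neighborhoods overlap in an area at most $C\e^{3/2}$. All other earlier arcs have centers at least $\rho^2/2$ away from that of $\alpha$; for arcs of $P$ this is (d). By \eqref{eq:circles} they obey the same overlap bound. The stretch therefore explores a new area at least $\e(2\La-9)-CN^2\e^{3/2}>\La\e$. This contradicts (c) and proves the claim.

\emph{Step 3.} Only deep passages hit obstacles of $B(x,w/2-2)$, and the first passage is simple. By Step 2, no obstacle in $B(x,w/4)$ has a second encounter before the horizon. Apply (a) to $c_0$ and to the next obstacle hit.
\end{proof}

Let $\phi_y$ be the flux of cuts at the node $y$. It is a measure on marked orbits with a distinguished cut, and its mass is at most $|U|$. A \emph{return} to $y$ is a further cut at $y$.

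\begin{lemma}\label{lem:horizon}
With overwhelming probability, for all nodes $y\in B(x,w/4)$,
\[
\EE_x\,\phi_y(\text{a quarter of the horizon is reached before the $m$-th return to }y)\le Cm\La w^{-1/2}.
\]
\end{lemma}

\begin{proof}
With overwhelming probability, the local arcs have $\EE_x$-expected flux at most $Cw^2$. Now consider the first arcs of deep passages. Those whose passage has more than $w^{3/2}$ arcs have expected flux at most $Cw^2/w^{3/2}$, by \eqref{eq:flux}. The others travel a distance $w/3$ within $w^{3/2}$ collisions. They have expected flux at most $1$, by Lemmas \ref{lem:IP} and \ref{lem:couple}. Conclude by \eqref{eq:flux}, with $\Sigma$ the cuts at $y$, and Markov's inequality.
\end{proof}

A \emph{past observable} at the node $x$ is a fixed function $G^-$, bounded by $1$, of the marked orbit before the path $\Gamma$ of the cut, back to the $m$-th previous cut at $x$. A \emph{future observable} $G^+$ is defined symmetrically. Set $\bar\phi=\theta_0|U|^2(1-e^{-2\mu})^2$.

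\begin{proposition}[Factorization]\label{prop:fact}
For given nodes $x,j$ and observables $G^\pm$ at $x$, w.o.p.
\[
\Big|\phi_x(G^-G^+)-\frac{\phi_x(G^-)\,\phi_x(G^+)}{\phi_x(1)}\Big|\le\delta,\qquad|\phi_x(1)-\bar\phi|\le\delta,
\]
and $|\phi_x(\text{the next cut is at }j)-\bar\phi\,p(j-x)|\le\delta$.
\end{proposition}

\begin{proof}
Take $x=0$. Let $A^+(\omega)$ be the integral over $q'\in U'$ of $G^+$, evaluated on the forward orbit of $z'(q')$, times the indicator of a collision within unit time. Define $A^-$ in the same way from $z(q)$, $q\in U$. We first show that w.o.p.
\begin{equation}\label{eq:AA}
\EE_x\phi_x(G^-G^+)=\theta_0\,\EE_x[A^-A^+]+o(\delta).
\end{equation}

The path $\Gamma(q,q')$ is realized when there is an obstacle at a specific point $c=c(q,q')$, and no other center in the $\e$-neighborhood $H$ of the path. We have $\frac\mu\e dc=(1+O(\e))k\,dq'$ and $|H|=2\e\,\mathrm{length}(\Gamma)+O(\e^2)$. By the Mecke formula and the choice of $\theta$, the measure $\EE_x\phi_x$ has the following description. Sample $(q,q',\omega)$ from $(1+O(\e))\theta_0\,dq\,dq'\,\PP_x$. Use the configuration $(\omega\setminus H)\cup\{c\}$, and require the two collisions within unit time. The right side of \eqref{eq:AA} has the same description with the configuration $\omega$.

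The law of $\omega\setminus H$ is at most $C\,\PP_x$. Apply Lemma \ref{lem:return} to this configuration, for fixed $q$, with $y(q')=c(q,q')$. Outside a set of mass $C\e^{1/10}$, no forward arc after the first aims at $c$ before the horizon. Such arcs miss $c$. Their centers are at least $\rho/2$ away from $q$ and $q'$. So by \eqref{eq:circles} they also miss the obstacles of $\omega\cap H$, which are independent of $\omega\setminus H$, except with probability $CN\sqrt\e$. These obstacles affect the first time unit with probability $O(\e)$. The same holds backward. The orbits in the two descriptions thus agree up to the horizon, and by Lemma \ref{lem:horizon} up to the $m$-th returns, outside a set of mass $o(\delta)$. This is \eqref{eq:AA}.

Now replace $G^\pm$ by zero when the $m$-th return needs more than $N/2$ local arcs. By \eqref{eq:flux}, w.o.p.\ this changes the $\phi_x$-integrals and their conditional means by at most $Cm/w$. After this truncation, Lemma \ref{lem:conc} applies to $\phi_x(G^-G^+)$, written as an integral over $z(q)$, and to $A^\pm$. Hence w.o.p.
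\[
\phi_x(G^-G^+)=\theta_0\,\EE_xA^-\,\EE_xA^++o(\delta).
\]
The same holds when one or both observables are replaced by $1$, which needs no truncation. For the observable $1$ we have $\EE_xA^\pm=|U|(1-e^{-2\mu})+O(\e)$. These four relations give the first two claims. For the last one, evaluate $\EE_xA^+$ in \eqref{eq:AA} by Lemma \ref{lem:couple}.
\end{proof}

We can now state the induction hypotheses. Let $\ell_n=10\La^{4n}$ and $\LL_n=\ell_n\Z^2$. We consider only levels $n$ with $\ell_n\le L^{1/4}$, so that $n\le\log L$. For a node $y$, let $Q_y$ be the square of side $L$ centered at $y$, and put
\[
V_n(y)=\LL_n\cup\{y\}\cup(\LL_0\setminus Q_y).
\]
For $V\subset\LL_0$ and $i,j\in V$ define
\[
J_V(i,j)=\phi_i(\text{the next cut in $V$ is at }j),\qquad \bar J_V(i,j)=\bar\phi\,P_i(S\text{ next visits $V$ at }j).
\]

\begin{definition}[Hypotheses at the node $y$]\
\begin{itemize}
\item[$(\mathrm T_n)$] The cuts at $y$ whose orbit, forward or backward, leaves $B(y,\ell_{n+1})$ before completing another cut in $\LL_n$ have flux at most $L^{-10}$.
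\item[$(\mathrm K_n)$] For $V=V_n(y)$ and all $i,j\in V\cap Q_y$, we have $|J_V(i,j)-\bar J_V(i,j)|\le\La^{-900}$.
\end{itemize}
Let $u_n$ and $u_n'$ be the suprema over $y$ of the probabilities that $(\mathrm T_n)$ and $(\mathrm K_n)$ fail. Set $u_{-1}=u'_{-1}=0$.
\end{definition}

\begin{lemma}[Markov approximation]\label{lem:markov}
Let $V=V_n(y)$, let $A\subset V\cap Q_y$ have at most $\La^{100}$ nodes, and let $i\in A$ and $k<m$. Denote by $Y_0=i,Y_1,\dots$ the nodes of the successive cuts in $V$. Let $\Psi$ be a fixed function of $(Y_1,\dots,Y_k)$, supported in $A^k$. Let $g$ be a fixed function of the orbit between the previous cut in $V$ and the cut at $Y_0$. Assume $|\Psi|,|g|\le1$. Then, w.o.p., $(\mathrm K_n)$ at $y$ implies
\[
|\phi_i(g\Psi)-\phi_i(g)\,\bar E_i\Psi|\le\La^{-600},
\]
where $\bar E_i$ refers to the successive visits of $S$ to $V$.
\end{lemma}

\begin{proof}
Let $\Psi_l(Y_0,\dots,Y_l)$ be the $\bar E_i$-conditional expectation of $\Psi$. By invariance of the flux, $\phi_i(g\Psi_{l+1})=\sum_{j,j'\in A}\phi_j(G^-_{jj'}G^+_{j'})$. Here the distinguished cut at $j$ is the $l$-th one,
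\[
G^-_{jj'}=\mathbf 1_{\{Y_0=i\}}\,g\,\Psi_{l+1}(Y_0,\dots,Y_{l-1},j,j'),
\]
and $G^+_{j'}$ indicates that the next cut in $V$ is at $j'$. By Proposition \ref{prop:fact} and $(\mathrm K_n)$, the sum equals $\phi_i(g\Psi_l)+O(|A|^2\La^{-900})$. Sum over $l<k$.
\end{proof}

\section{Long excursions}\label{sec:T}

This section proves the following estimate.

\begin{proposition}\label{prop:tail}
$u_n\le L^C(u_{n-1}+u'_{n-1}+e^{-\La/C})$.
\end{proposition}

The threshold $L^{-10}$ is far below the errors of Section \ref{sec:M}, so we need to randomize even very atypical orbits. The danger is an orbit that enters new territory by tiny increments, and only grazes the new obstacles. We first show that this is geometrically impossible. Put
\[
h=\e^{2/3}|\log\e|,\qquad\lambda=\e^{2/3}/|\log\e|,\qquad\text{so that }\lambda\sqrt h=o(\e).
\]

\begin{definition}[Opportunity]
A time $t\in\e^2\mathbb N$ is an opportunity if two conditions hold. First, the free arc of length $\lambda$ ahead of the particle meets no obstacle hit so far. Second, for one of the signs $\pm$, the following strip is unexplored: the centers which this arc would touch after a time in $[\lambda/2,\lambda]$, with impact parameter $\pm b\in[\frac35,\frac45]$.
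\end{definition}

\begin{lemma}[Barriers]\label{lem:barrier}
Fix $o\in\R^2$. With overwhelming probability, every orbit which starts outside $B(o,3)$ and reaches $B(o,1)$ has, before doing so, at least $1/(Ch)$ opportunities inside $B(o,3)$, separated in time by more than $\lambda$.
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} Fix $r\in[\frac32,2]$, and let $\omega_r$ be the set of centers with $r-2h\le|c-o|<r$. We roll a disk of radius $\frac12$ around $\omega_r$, as for the $\alpha$-hull of \cite{EKS}. Let
\[
Z=\{\zeta:\ |\zeta-o|\ge r,\ \mathrm{dist}(\zeta,\omega_r)\ge\tfrac12\},\qquad d(x)=\mathrm{dist}(x,Z)-\tfrac12 .
\]
We call $d$ the depth. It is nonnegative on $\omega_r$, and the points of $\omega_r$ of depth $0$ are called \emph{pins}. We say that $r$ is a \emph{barrier} if:
\begin{itemize}
\item[(i)] $|\zeta-o|\ge r+\frac12-h$ for all $\zeta\in Z$;
\item[(ii)] no two points of $\omega_r$ are within $100\lambda$ of each other;
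\item[(iii)] no center is within $10\e$ of $\partial B(o,r)$;
\item[(iv)] no point of $\omega_r$ has depth in $(0,10\e]$.
\end{itemize}
Under (i), in the ring $r-3h\le|x-o|\le r+h$ we have $r-|x-o|-h\le d(x)\le r-|x-o|$. In this ring, if $\zeta\in Z$ and $|x-\zeta|\le\frac12+Ch$, then the direction of $x-\zeta$ is within $C\sqrt h$ of the inward radial direction. Hence the same is true of $\nabla d$. For a barrier, every center other than a pin has $|d|\ge10\e$.

Condition (i) holds with probability tending to $1$. Indeed it suffices that $O(h^{-1/2})$ fixed rectangles of area $h^{3/2}/C$ be occupied. Condition (ii) fails with probability $O(h\lambda^2/\e^2)=o(1)$. Condition (iii) has probability at least $1/C$, and we condition on it. The set $Z$ is stable under outward radial motion. It is therefore determined by the pins, and it is unchanged when points of positive depth are added. So, given the pins, the other points are Poisson in $\{d>0\}$. Under (i) the region in (iv) has area at most $C\e$.

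Thus $r$ is a barrier with probability at least $1/C$. Radii spaced by $4h$ give independent events, so w.o.p.\ there are $1/(Ch)$ barriers among them. It remains to find, for each barrier, an opportunity at depth $O(\e)$ during its first crossing.

\emph{Step 2: the orbit cannot turn back.} Write $X(t)$ for the position. Let $t_0$ be the first time at which $d(X)=\e/10$. Let $\zeta$ be a limit of points of $Z$ nearest to $X(t)$ as $t\uparrow t_0$, and put $F(x)=|x-\zeta|-\frac12$. Then $F\ge d$ and $F(X(t_0))=\e/10$, and $F(X)$ has nonnegative left derivative at $t_0$.

The circle $\{F=0\}$ carries a pin on each side of the segment from $\zeta$ to $X(t_0)$. Otherwise $\zeta$ could be moved closer to $X(t_0)$ within $Z$. These two pins span a sector with vertex $\zeta$ and angle $O(\sqrt h)$. The arc of $\{F=0\}$ between them has depth $0$. Indeed, an open disk $B(\zeta',\frac12)$, $\zeta'\in Z$, meeting this arc would have $|\zeta-\zeta'|\le C\sqrt h$. It would then cover almost half of the circle, and so contain one of the two pins. It follows that $d=(1+o(1))F$ in the part of the sector where $0\le F\le\e$.

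Along arcs, $\frac{d^2}{dt^2}|X-\zeta|^2\ge2(1-|X-\zeta|)\ge\frac12$ in the region considered. At a collision with a pin at depth at least $\e/20$, the outer normal $\mathbf n$ of the obstacle has $\mathbf n\cdot\nabla F\ge1/30$. Such a collision increases $\frac d{dt}|X-\zeta|^2$ by at least $|v\cdot\mathbf n|/C$. The two pins block the sides of the sector for $0\le F<\e$, and no obstacles other than pins reach these depths. So $F(X)$ increases, and reaches $0.9\e$ inside the sector at a time $t_1\le t_0+C\sqrt\e$.

\emph{Step 3: the opportunity.} Within distance $3\lambda$ of $X(t_1)$ we have $d=F+o(\e)$, because $\lambda\sqrt h=o(\e)$. Take the first time of $\e^2\mathbb N$ after $t_1$. If the arc of length $\lambda$ ahead meets no pin, call this time $t_2$. Otherwise the particle hits that pin, at depth at most $\e$, and we let $t_2$ be the next time of $\e^2\mathbb N$. By (ii) the arc ahead then meets no pin.

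In both cases $F$ increases on $[t_0,t_2]$ and along the arc ahead, so this arc has depth at least $0.8\e$. The past path has depth at most $2\e$, so it has hit no obstacle of positive depth. This gives the first condition for an opportunity.

Choose the strip on the side towards which $F$ increases. Each of its centers has a value of $F$ exceeding that of its contact point by at least $\e/2$. Its depth is thus more than $1.2\e$, and it was not explored before $t_0$. For the interval $[t_0,t_2]$ there are two cases.
\begin{itemize}
\item If $\frac d{dt}F(X)\ge4\e/\lambda$ at $t_2$, then $F>F(X(t_2))+\e$ on the strip, while $F(X)\le F(X(t_2))$ on $[t_0,t_2]$.
\item Otherwise, by the monotonicity in Step 2, the collisions in $[t_0,t_2]$ have total deflection $O(\e/\lambda)$. This part of the path is then almost straight, and it lies at least $\lambda/3$ behind the strip.
\end{itemize}
In both cases the strip is unexplored.
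\end{proof}

Next we show that a collision at an opportunity has a good chance of ending the excursion. Put $R=10\La^2\ell_n$. A \emph{box} is a set $B(x,\lambda/100)\times I$, where $x\in\frac\lambda{100}\Z^2$ and $I$ is one of $100$ equal intervals partitioning $S^1$. A point of the box is \emph{good} if its orbit satisfies two conditions:
\begin{itemize}
\item it has no collision during $[-20\lambda,20\lambda]$;
\item it then completes a cut in $\LL_n$, other than its first collision, within $N$ local arcs, before it re-enters $B(x,10\lambda)$ or leaves $B(x,R)$.
\end{itemize}

\begin{lemma}\label{lem:good}
In a given box, the good points have relative measure at least $(1-\kappa)/2$, except with probability $L^C(u_{n-1}+u'_{n-1}+e^{-\La/C})$.
\end{lemma}

\begin{proof}
Call a cut at $y$ \emph{fast} if $y\in\LL_n$, or if the orbit completes a cut in $\LL_n$ before leaving $B(y,2\La^2\ell_n)$ and before the $m$-th return to $y$. For $n=0$ all cuts are fast. Let $n\ge1$. The ball $B(y,\La^2\ell_n)$ contains at most $C\La^{12}$ nodes of $V_{n-1}(y)$. By (W1) and (W2), except with probability $\La^{-20}$, the walk from $y$ hits $\LL_n$ before leaving this ball and in fewer than $m$ visits to $V_{n-1}(y)$. Lemma \ref{lem:markov} transfers this to the cuts, and $(\mathrm T_{n-1})$ confines the orbit between them. So
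\[
\phi_y(\text{not fast})\le1/\La\qquad\text{for all nodes }y\in B(x,w),
\]
outside an event $\Omega$ whose probability has the form in the statement. By Markov's inequality, at the cost of a factor $\La$, we may fix an exterior configuration for which $\PP_x(\Omega)\le1/\La$ and Lemma \ref{lem:horizon} holds.

Call a non-circling arc centered in $B(x,10)$ \emph{bad} unless its orbit completes a cut in $\LL_n$, from its third collision on, before leaving $B(x,R)$ and within half the horizon. Fix a large integer $M$. By Lemma \ref{lem:couple}, the arcs with no cut among the collisions $3,\dots,M$ have expected flux $o_M(1)+o(1)$, where $o_M(1)\to0$ as $M\to\infty$. Every other bad arc leads within $M$ steps to a cut, at one of $CM^2$ nodes, which is not fast or is exceptional in Lemma \ref{lem:horizon}. By invariance of the flux these arcs contribute $o(1)$. Since $M$ is arbitrary, $\EE_x\nu(\text{bad})=o(1)$.

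Now fix $z$ in the box. By Lemma \ref{lem:couple}, the following holds with $\PP_x$-probability $1-\kappa-o_M(1)-o(1)$. There is no collision during $[-20\lambda,20\lambda]$. The orbit then hits an obstacle $c$ exactly $j\le M$ times in a row, and goes on to another obstacle, without re-entering $B(x,10\lambda)$.

The last of these arcs is part of a non-circling arc $\alpha$ of $\omega\setminus\{c\}$, with center $q_j(c)$. The point $z$ is good unless $\alpha$ is bad, or a later arc of its orbit in $\omega\setminus\{c\}$ aims at $x$ or at $c$ before the horizon. Apply the Mecke formula to $c$, and split the annulus as in Lemma \ref{lem:spread}. On each piece $c$ is a function of $q_j$, so Lemma \ref{lem:return} applies to both targets. The probability of failure is at most $CM^2(s+o(1)/s)$ for any fixed $s$. Hence $\PP_x(z\text{ is good})\ge1-\kappa-o(1)$, uniformly in $z$.

The guiding center of a uniform point of the box has density at most $C/\lambda$. Lemma \ref{lem:conc} concludes the proof.
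\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Start the Lorentz process at a fixed phase point, and average over $\omega$. Let $A_j$ be the event that it reaches distance $10jR$ without completing a cut in $\LL_n$, the first collision being ignored. Put $P_j=\PP(A_j)$. Let $u$ be the probability that the conclusion of Lemma \ref{lem:barrier} or \ref{lem:good} fails for some $o\in\Z^2$, or some box, within distance $\ell_{n+1}$ of the start. Then $u\le L^C(u_{n-1}+u'_{n-1}+e^{-\La/C})$.

Let $j<\La$. On $A_j$, consider the opportunities between the first times at which the distances $10jR$ and $(10j+5)R$ are reached. Select greedily among them stopping times $\tau_1<\tau_2<\cdots$, more than $\lambda$ apart, keeping at most $\lfloor1/\lambda\rfloor$. An orbit crossing this annulus enters $B(o,1)$ for at least $R/C$ points $o\in\Z^2$ whose balls $B(o,3)$ are well separated and contained in the annulus. We have $R/(Ch)\ge1/\lambda$. So on $A_{j+1}$ all the $\tau_i$ exist, unless Lemma \ref{lem:barrier} fails.

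At $\tau_i$, choose a box centered within $\lambda/100$ of the point at distance $3\lambda/4$ ahead. Take its interval $I$ to contain the direction perpendicular to the arc and pointing away from the strip. The circle of each point $z$ of this box is the outgoing circle of a collision with some $c$ in the strip. Here $\e^{-1}dc$ is comparable to the area element of the guiding center of $z$.

Call $i$ a \emph{success} if the next collision is with an obstacle $c$ of the strip, and sends the particle along the orbit of a point of the box which is good for $\omega\setminus\{c\}$. That orbit does not meet $c$ again before its cut in $\LL_n$. So a success excludes $A_{j+1}$. If the conclusion of Lemma \ref{lem:good} holds, the guiding centers of the good points fill an area at least $\lambda/C$, on average over the marks. The strip is unexplored, so the Mecke formula applies conditionally on the past $\mathcal F_{\tau_i}$. It gives
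\[
\PP(i\text{ is a success}\mid\mathcal F_{\tau_i})\ge\frac\lambda C\Big(1-C\lambda-\PP(\text{Lemma \ref{lem:good} fails for the box}\mid\mathcal F_{\tau_i})\Big).
\]
The term $C\lambda$ accounts for other unknown obstacles on the arc.

Let $\mathcal N$ be the number of successes. Summing over $i$ gives $\EE\mathcal N\ge P_{j+1}/C-Cu$. A success requires hitting a new obstacle during $(\tau_i,\tau_i+\lambda]$, which has conditional probability at most $C\lambda$. Hence $\EE\mathcal N^2\le CP_j$. By the Cauchy--Schwarz inequality,
\[
(P_{j+1}/C-Cu)_+^2\le CP_j\,(P_j-P_{j+1}).
\]
Therefore $P_{j+1}\le\max\{(1-1/C)P_j,\,Cu\}$, and $P_\La\le e^{-\La/C}+Cu$.

Finally, $10\La R<\ell_{n+1}/2$. Integrate the bound over the starting points $z'(q')$ at the node $y$, and do the same backward. The flux in $(\mathrm T_n)$ thus has expectation at most $C(e^{-\La/C}+u)$. Markov's inequality completes the proof.
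\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:P}

Two steps remain. We first close the induction by comparing the two networks. We then recover the path, with its time parametrization, from the sequence of cuts.

\begin{proposition}\label{prop:net}
$u'_n\le L^C(u_0+\dots+u_n+e^{-\La/C})$.
\end{proposition}

\begin{proof}
Fix $y$ and put $Q=Q_y$. We may assume $u_0\le L^{-10}$. We shall use $L^C$ instances of Proposition \ref{prop:fact} and of $(\mathrm T_l)$, $l\le n$, and we work on the event that they all hold. Define
\[
\cL_V(i,j)=\phi_i(1)\mathbf 1_{\{i=j\}}-J_V(i,j),\qquad \bar\cL_V(i,j)=\bar\phi\,\mathbf 1_{\{i=j\}}-\bar J_V(i,j).
\]
We regard these matrices as bilinear forms on functions vanishing outside $Q$, and we drop the subscript when $V=\LL_0$. If $V\supset\LL_0\setminus Q$, then $\bar\cL_V$ is the Schur complement of $\bar\cL$ onto $V\cap Q$, by the Markov property.

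Let $\cE(f)$ be the sum of $(f(i)-f(j))^2$ over nearest neighbors of $\LL_0$, and let $\cE_{\mathsf R}$ be its restriction to a square $\mathsf R$. Set
\[
\|\Delta\|=\sup_{f,g}\frac{|\langle g,\Delta f\rangle|}{\cE(g)^{1/2}\cE(f)^{1/2}}.
\]
Since $p$ is symmetric and positive, $\langle f,\bar\cL f\rangle\ge\cE(f)/C$. The logarithmic bound on effective resistances in the square lattice gives, for squares of side at most $L$,
\begin{equation}\label{eq:res}
(\mathrm{osc}_{\mathsf R}f)^2\le C\log L\;\cE_{\mathsf R}(f),\qquad\|f\|_\infty^2\le C\log L\;\cE(f).
\end{equation}
Suppose that $\Delta$ is supported on $A\times A$, with $A\subset\mathsf R$, and has zero row and column sums. We can then subtract constants from $f$ and $g$, and obtain
\begin{equation}\label{eq:circ}
|\langle g,\Delta f\rangle|\le C|A|^2\log L\;\max_{i,j}|\Delta(i,j)|\;\cE_{\mathsf R}(g)^{1/2}\cE_{\mathsf R}(f)^{1/2}.
\end{equation}
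We apply this $O(L^2)$ times. Each time, the conditions on the support and the sums hold only up to errors of total size at most $L^{-7}$. By \eqref{eq:res}, these errors together contribute at most $L^{-4}$ to the norm. We call them negligible.

By Poincar\'e recurrence, almost every bounded orbit with a cut at a node has infinitely many cuts there, in both time directions. So if $V\supset\LL_l$, hypothesis $(\mathrm T_l)$ at $i$ implies that the $i$-th row and column sums of $J_V$ are within $L^{-10}$ of $\phi_i(1)$.

\emph{Step 1: the finest scale.} Let $\omega'$ be an independent copy of $\omega$. Change $\omega$ into $\omega'$ one unit square at a time within distance $L$ of $Q$, and then in the rest of the plane at once. Each intermediate configuration is Poisson. We require $(\mathrm T_0)$ and the last two estimates of Proposition \ref{prop:fact} for each of them, at all nodes within distance $2L$ of $Q$.

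The last change has a negligible effect on $\cL$. A change in one unit square alters $\cL$ by a matrix with entries at most $4\delta$. Up to negligible errors, this matrix has zero row and column sums, and it is supported on the $C\La^8$ nodes within $2\ell_1$ of the square. Each bond lies in at most $C\La^8$ of the corresponding squares $\mathsf R$. By \eqref{eq:circ} and the Cauchy--Schwarz inequality, $\|\cL(\omega)-\cL(\omega')\|\le\La^{25}\delta$. This norm is always at most $L^C$. Averaging over $\omega'$ and using Markov's inequality, we get $\|\cL-\EE\cL\|\le2\La^{25}\delta$, except with probability $L^C(u_0+e^{-\La/C})$.

The matrix $\EE\cL-\bar\cL$ is translation invariant. It is symmetric, by invariance under the rotation by $\pi$. Up to an error of norm $L^{-4}$, it is a combination of the second differences $2f(\cdot)-f(\cdot+j)-f(\cdot-j)$, $|j|\le\ell_1$, with coefficients $O(\delta)$. Each of these has norm at most $C|j|^2$. Altogether,
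\[
\|\cL-\bar\cL\|\le\La^{26}\delta.
\]

\emph{Step 2: elimination.} For $l=1,\dots,n$, remove the nodes of $V_{l-1}(y)\setminus V_l(y)$ one at a time, in a fixed order. We prove by induction that, for the current set $V$,
\begin{equation}\label{eq:schur}
\cL_V\text{ is the Schur complement of }\bar\cL+\Delta\text{ onto }V\cap Q,\quad\text{with }\|\Delta\|\le\La^{60}\delta.
\end{equation}

First we draw a consequence of \eqref{eq:schur}. For $j\in V\cap Q$, let $f_j$ be the function equal to $\mathbf 1_{\{j\}}$ on $V$ and such that $(\bar\cL+\Delta)f_j=0$ off $V$. Then $\cL_V(j,j)=\langle f_j,(\bar\cL+\Delta)f_j\rangle\ge\cE(f_j)/C$. Since $\cL_V(j,j)\le|U|$, and by \eqref{eq:res},
\begin{equation}\label{eq:cap}
\cE(f_j)\le C,\qquad\cL_V(j,j)\ge1/(C\log L).
\end{equation}

Now remove the node $k$. Merge the nodes outside $Q$ into a single index, at which all test functions vanish. For $i,j\ne k$, let $H(i,j)$ be the flux of the orbits whose successive cuts in $V$ are at $i$, then at $k$ one or more times, and then at $j$. Thus $J_{V\setminus\{k\}}=J_V+H$. Put
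\[
\Delta_k(i,j)=\frac{J_V(i,k)\,J_V(k,j)}{\cL_V(k,k)}-H(i,j).
\]
Then $\cL_{V\setminus\{k\}}$ is the Schur complement of $\cL_V$, plus $\Delta_k$. Since $\Delta_k$ lives on the retained nodes, $\cL_{V\setminus\{k\}}$ is the Schur complement of $\bar\cL+\Delta+\Delta_k$.

We estimate the entries of $\Delta_k$. Let $G^-_s$ indicate that a cut at $k$ is the $s$-th consecutive one after a cut at $i$, among the cuts in $V$. Let $\vartheta=J_V(k,k)/\phi_k(1)$. By \eqref{eq:cap}, $\vartheta\le1-1/(C\log L)$. Repeated use of Proposition \ref{prop:fact} gives
\[
\phi_k(G^-_s)=J_V(i,k)\,\vartheta^{s-1}+O(s\delta),\qquad s\le\La.
\]
One more use shows that the orbits with exactly $s$ cuts at $k$ contribute $\phi_k(G_s^-)J_V(k,j)/\phi_k(1)+O(\delta)$ to $H(i,j)$. Those with more than $\La$ contribute at most $\phi_k(G^-_\La)=O(\La\delta)$. Summing the geometric series, we find $|\Delta_k(i,j)|\le C\La^2\delta$.

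We have $V\setminus\{k\}\supset\LL_l$. By $(\mathrm T_l)$ at $k$ and recurrence, both terms of $\Delta_k$ have row sums $J_V(i,k)$ and column sums $J_V(k,j)$, up to negligible errors. For the same reason, up to negligible errors, $\Delta_k$ is supported on the indices within distance $\ell_{l+1}$ of $k$. There are at most $C\La^{16}$ of them. At level $l$, each bond belongs to at most $C\La^{16}$ of the corresponding squares $\mathsf R$. By \eqref{eq:circ}, any partial sum of the $\Delta_k$ of one level has norm at most $C\La^{50}\delta\log L$. There are at most $\log L$ levels, so \eqref{eq:schur} propagates.

\emph{Step 3: conclusion.} Let $V=V_n(y)$, and define $\bar f_i$ like $f_i$ but with $\Delta=0$. Then $\cL_V(i,j)=\langle\bar f_i,(\bar\cL+\Delta)f_j\rangle$. By the symmetry of $\bar\cL$, also $\bar\cL_V(i,j)=\langle\bar f_i,\bar\cL f_j\rangle$. By \eqref{eq:cap}, which holds for $\bar f_i$ too, the difference is at most $C\|\Delta\|\le C\La^{-940}$. This implies $(\mathrm K_n)$.
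\end{proof}

\noindent{\em End of the proof of Theorem \ref{thm:main}.}
By approximation in $L^1$, we may assume that $f_0$ is bounded and compactly supported. Constants may now depend on $f_0$ and $\Phi$. If $T<100\La^{30}$, then \eqref{eq:main} follows directly from Lemmas \ref{lem:couple} and \ref{lem:conc}. Otherwise choose $n$ such that $\ell=\ell_n$ satisfies
\[
\La^{30}\ell^2\le T<\La^{38}\ell^2.
\]
This level is admissible, since $T\le\exp(\e^{-a/4})\le L^{1/2}$. Propositions \ref{prop:tail} and \ref{prop:net} give
\[
u_n+u'_n\le L^{C(n+1)}e^{-\La/C}\le\exp(C\La^{2/3}-\La/C).
\]
So $(\mathrm T_n)$ and $(\mathrm K_n)$ hold w.o.p.\ at all nodes of $\mathcal B=B(0,\La^{43}\ell)$. All the statements below hold w.o.p., uniformly in $T$.

An \emph{edge} is the piece of an orbit from a cut in $\LL_n$ to the next. Put $\bar n=(\ell/10)^2$ and $K=\lceil2T/(\bar\tau\bar n)\rceil$, so that $\La^{30}/C\le K\le C\La^{38}$. An edge is \emph{short} if it stays within distance $\ell_{n+1}=o(\sqrt T)$ of its initial node. By $(\mathrm T_n)$, the other edges meeting the cuts of $\mathcal B$ in the way described there have total flux at most $L^{-8}$, and can be ignored. A sequence of $K+1$ short edges starting within $C\ell_{n+1}$ of the origin stays in $\mathcal B$.

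\emph{Step 1: two exceptional sets.} A cut at $y\notin\LL_n$ is \emph{late} if the $\La$ preceding cuts in $V_n(y)$ are all at $y$. By Lemma \ref{lem:markov} and (W1), the late cuts at any node of $\mathcal B$ have flux at most $C\La^{-600}$.

A non-circling phase point is \emph{irregular} if its number of cuts in the next $\La$ time units differs from $\La/\bar\tau$ by more than $\La^{3/4}$. For the Boltzmann process this has probability at most $Ce^{-\sqrt\La/C}$. By Lemmas \ref{lem:couple} and \ref{lem:conc}, the irregular points over any unit square in $\mathcal B$ have Liouville measure at most $\delta$. By the same lemmas, the circling points have $f_0$-measure $\kappa+o(1)$, and the covered points have $f_0$-measure $o(1)$. Together they contribute $\kappa\Phi(0)+o(1)$ to the integral in \eqref{eq:main}.

\emph{Step 2: the initial law.} For a cut in $\LL_n$, let $g$ be the time integral of $f_0$ along the edge ending at it, restricted to the points whose next cut comes within time $\La$ and is not late. These next cuts lie at $C\La^2$ nodes, with at most $\La$ at each node. So $g\le C\La^4$.

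By Step 1 and $(\mathrm T_n)$, the non-circling points that are not counted in this way have $f_0$-measure $o(1)$. Here we use that, on almost every bounded orbit without cuts in $\LL_n$, all cuts are late. Since Liouville measure is flux times time, the non-circling orbits issued from $f_0$ are represented, up to mass $o(1)$, by
\[
\mathbf P=\sum_{i\in\LL_n,\ |i|\le2\ell_{n+1}}g\,\phi_i .
\]
This measure has mass $1-\kappa+o(1)$. Let $Y_0,Y_1,\dots$ be the nodes of the successive cuts in $\LL_n$, and let $t_0,t_1,\dots$ be their times, measured from the start of the orbit.

\emph{Step 3: the nodes.} By Kac's formula on the torus $\LL_0/\LL_n$, the walk $S$ returns to $\LL_n$ after $\bar n$ steps on average. By (W2), and since $K\gg\log^2L$, the law of large numbers holds for $K$ such returns. By \eqref{eq:walk}, for the visits of $S$ to $\LL_n$ we thus have
\begin{equation}\label{eq:Y}
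T^{-1/2}\,Y_{\lfloor tT/(\bar\tau\bar n)\rfloor}\Rightarrow\sqrt{2D}\,W(t),\qquad t\in[0,2].
\end{equation}
The ball $\mathcal B$ contains at most $C\La^{86}$ nodes of $\LL_n$. Apply Lemma \ref{lem:markov} with $V=V_n(0)$. Each prescribed bounded function of $(Y_0,\dots,Y_K)$ then has, up to $o(1)$, the same mean under the normalized measure $\mathbf P$ as for the walk. We use this for $\Phi$ of the linear interpolation of \eqref{eq:Y}, and for its modulus of continuity.

\emph{Step 4: the times.} It remains to prove that, in $\mathbf P$-measure,
\begin{equation}\label{eq:time}
\max_{k\le K}|t_k-k\bar\tau\bar n|=o(T).
\end{equation}
Let $n_k$ be the number of cuts that are not late on the edge starting at $Y_k$, its initial cut included. Set $n_k=0$ if this edge is not short. Then $n_k\le C\La^9\ell^2$.

Consider a cut at $i\in\LL_n\cap\mathcal B$. Its edge contains at least $s$ cuts at $y\notin\LL_n$ when the next $s$ cuts in $V_n(y)$ are at $y$. Apply Lemma \ref{lem:markov} to these events, and sum over $s\le\La$ and $|y-i|\le\ell_{n+1}$. For the walk, the full sum is $\bar n-1$, and the truncation error is negligible by (W1) and (W2). Hence
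\[
|\phi_i(n_0-\bar n)|\le C\La^{-591}\ell^2.
\]
For $k<k'$, decompose according to the value of $Y_{k'}$, and apply Proposition \ref{prop:fact} at that node. Take as past observable a multiple of $g\,(n_k-\bar n)$, and as future observable a multiple of $n_{k'}-\bar n$. The $\mathbf P$-integral of $(n_k-\bar n)(n_{k'}-\bar n)$ is then $O(\La^{-400}\ell^4)$. So for $K'\le K$,
\[
\int\Big(\sum_{k<K'}(n_k-\bar n)\Big)^2d\mathbf P\le C\big(K\La^{18}+K^2\La^{-400}\big)\ell^4=o(T^2).
\]

By invariance of the flux and Step 1, the $\mathbf P$-integral of the number of late cuts on these edges, and on the edge ending at $Y_0$, is at most
\[
C\La^4\cdot K\cdot\La^{86}\ell^2\cdot\La^{-600}=o(T).
\]
The same bound holds for the time spent at irregular points. Thus the total number of cuts up to time $t_k$ is $k\bar n+o(T)$. On the other hand, successive cuts are at least $1/10$ apart in time. Averaging over time windows of length $\La$ shows that the number of cuts up to time $t$ is
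\[
\big(1+O(\La^{-1/4})\big)\,t/\bar\tau+O\big(\La+\text{irregular time in }[0,t]\big).
\]
This gives $t_k=k\bar\tau\bar n+o(T)$ for each $k$, and \eqref{eq:time} follows by monotonicity.

Between $t_k$ and $t_{k+1}$ the particle is within $o(\sqrt T)$ of $Y_k$, and before $t_0$ it is within $o(\sqrt T)$ of the origin. Steps 1--4 therefore show that, w.o.p., the integral in \eqref{eq:main} is within $\eta/2$ of the right side of \eqref{eq:BM}. By Lemma \ref{lem:IP}, so is $E\,\Phi(\xi_T)$. Since $e^{-\La/C}\le\exp(-\e^{-a_0})$, the theorem is proved. \qed

\end{document}
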